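\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}

\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\PP{\mathbb{P}}
\def\HH{\mathbb{H}}
\def\Oscr{\mathcal{O}}
\def\Escr{\mathcal{E}}
\def\Cscr{\mathcal{C}}
\def\cdh{\mathrm{cdh}}
\def\Kinf{K^{\mathrm{inf}}}
\def\Krel{K^{\mathrm{rel}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Tot}{Tot}

\title{Fano varieties whose cones have no non-commutative resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The anticanonical cone over a del Pezzo surface has a non-commutative crepant resolution, built from a full exceptional collection. We show that this does not extend to higher dimension. In every dimension $\ge 6$ there is a smooth Fano variety with a full strong exceptional collection whose anticanonical cone has no non-commutative resolution, crepant or not.

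The reason is a general vanishing theorem: if an isolated singularity has a non-commutative resolution, then its Du Bois invariants $b^{p,q}$ are zero for $q>p$.
\end{abstract}
\maketitle

\section{Introduction}
All varieties are defined over $\CC$. Let $Y=\Spec R$ be a normal affine variety. A \emph{non-commutative resolution} (NCR) of $R$ is an algebra $\End_R(M)$ of finite global dimension, with $M$ a finitely generated faithful $R$-module \cite{DITV}. For Gorenstein $R$ it is \emph{crepant} (an NCCR) if $M$ is reflexive and $\End_R(M)$ is Cohen--Macaulay \cite{VdB}. By a \emph{weak NCR} we will mean any $R$-algebra of finite global dimension which is finitely generated and faithful as an $R$-module. This includes NCRs as well as their twisted and ramified variants.

\medskip

For an ample line bundle $L$ on a smooth projective variety $Z$ put
\[
R(Z,L)=\bigoplus_{j\ge 0}H^0(Z,L^{j}).
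\]
Suppose that $Z$ is Fano of dimension $n$ and that it has an \emph{$n$-tilting bundle}, i.e.\ a tilting bundle whose endomorphism ring has global dimension $n$. Such a bundle pulls back to a tilting bundle on the total space $\Tot(\omega_Z)$, and this produces an NCCR of the anticanonical ring $R(Z,\omega_Z^{-1})$ (see \cite[\S7]{VdB}, \cite{To}). Geometric helices \cite{BS} are the standard source of these bundles.

Every del Pezzo surface has a $2$-tilting bundle. In higher dimension a Fano variety need not have a tilting bundle at all. So the natural problem is whether a Fano variety which has one also has an $n$-tilting bundle, or at least whether its anticanonical ring has an NCCR. We answer both questions in the negative.

\begin{theorem}\label{th:fano}
Let $n\ge 6$ and let $Z\subset \PP^4\times\PP^{n-3}$ be a general divisor of bidegree $(4,1)$. Then $Z$ is a smooth Fano variety of dimension $n$ with the following properties.
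\begin{enumerate}
\item\label{f1} $Z$ has a full strong exceptional collection of sheaves. For $n\ge 7$ these may be taken to be line bundles.
\item\label{f2} $\Tot(\omega_Z)$ has no tilting object. Moreover $Z$ has no geometric helix, and it is not derived equivalent to a finite dimensional algebra of global dimension $\le n$.
\item\label{f3} $R(Z,\omega_Z^{-1})$ has no weak NCR. In particular it has no NCCR.
\end{enumerate}
\end{theorem}

For $n=7$ one may take $Z=\{\sum_{i=0}^4 x_i^4y_i=0\}$, which is a $\PP^3$-bundle over $\PP^4$.

\medskip

Part \eqref{f3} comes from an obstruction which applies to arbitrary isolated singularities. Let $S\subset Y$ be a finite set such that $Y-S$ is smooth. Let $\pi:X\to Y$ be a projective resolution which is an isomorphism over $Y-S$ and for which $E=\pi^{-1}(S)_{\mathrm{red}}$ is a simple normal crossing divisor. The \emph{Du Bois invariants} \cite{St} of $Y$ are the numbers
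\[
b^{p,q}=\dim H^q(X,\Omega^p_X(\log E)(-E))\qquad (p\ge 0,\ q>0).
\]

\begin{theorem}\label{th:van}
Let $Y=\Spec R$ be a normal affine variety with isolated singularities and assume that $R$ has a weak NCR.
\begin{enumerate}
\item\label{v1} We have $b^{p,q}=0$ for all $q>p$.
\item\label{v2} If $R=R(Z,L)$ then $H^q(Z,\Omega^p_Z\otimes L^j)=0$ for all $q>p$ and $j>0$.
\item\label{v3} If $Y$ is a hypersurface of dimension $d\ge 2$ in a smooth variety, then the minimal exponent at each singular point is at least $\lfloor d/2\rfloor$. In particular, for $d=4$ and for $d\ge 6$ all singular points are double points.
\end{enumerate}
\end{theorem}

Stafford and Van den Bergh proved that an NCCR forces rational singularities \cite{SV}, which for NCCRs contains the case $p=0$ of \eqref{v1}. Dao, Iyama, Takahashi and Vial obtained obstructions to NCRs from finite generation of Grothendieck groups \cite{DITV}. Neither obstruction applies to the rings in Theorem \ref{th:fano}. Indeed these have the crepant resolution $\Tot(\omega_Z)$, and their Grothendieck groups are finitely generated because $K_0(Z)$ is.

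The problem of determining the varieties with an $n$-tilting bundle is raised by Tomonaga in \cite{To}. He shows that they are weak Fano and that for surfaces the converse holds. The NCCRs of cones over del Pezzo surfaces are classified in \cite{NV}, and further constructions in higher dimension are given in \cite{HN}. We do not decide whether there are examples as in Theorem \ref{th:fano} with $3\le n\le 5$.

\begin{remark}
Completing the ring in Theorem \ref{th:fano}\eqref{f3} at the vertex does not help to obtain an NCCR. A module defining an NCCR is locally free on the regular locus, so by \cite[Th\'eor\`eme 3]{El} it is defined on an affine \'etale neighbourhood of the vertex. After shrinking, it gives an NCCR of this neighbourhood. As the Du Bois invariants are \'etale local, the proof of Theorem \ref{th:fano}\eqref{f3} again yields a contradiction.

Passing to a Veronese subring does help to obtain an NCR. For $n\ge 7$ and $m\gg0$, Serre vanishing shows that the tilting bundle on $Z$ pulls back to a tilting bundle on $\Tot(\omega_Z^m)$, whose endomorphism ring is an NCR of $R(Z,\omega_Z^{-m})$.
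\end{remark}

\section{Acknowledgement}
Two ideas in this note are borrowed. The use of negative Hochschild homology as an obstruction to tilting objects is due to Buchweitz and Hille \cite{BH}, and Theorem \ref{th:fano}\eqref{f2} is their argument applied to our example. The comparison of $K$-regularity with cdh descent for cyclic homology, and its relation to Du Bois invariants, is due to Corti\~nas, Haesemeyer, Schlichting, Walker and Weibel \cite{CHSW,CHW,CHWW}. We use it to reach algebras which are not known to be derived equivalent to any variety.

\section{Cyclic homology in the cdh topology}\label{sec:cdh}
In this section schemes are separated and of finite type over $\CC$. We write $K$ for non-connective $K$-theory and $HC$, $HN$, $HP$ for cyclic, negative cyclic and periodic cyclic homology \emph{over $\QQ$}. These are Morita invariant functors from small $\QQ$-linear dg categories to spectra, and we evaluate them on rings and schemes through perfect complexes \cite{Ke}. There is a Chern character $K\to HN$ (see e.g.\ \cite{CT}), whose fibre is denoted by $\Kinf$. For any functor $\Phi$ of this kind put
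\[
h\Phi(\Cscr)=|\Phi(\Cscr\otimes_\QQ\QQ[\Delta^\bullet])|,
\]
where $\QQ[\Delta^i]=\QQ[t_0,\dots,t_i]/(\sum t_j-1)$. Thus $hK=KH$ is homotopy $K$-theory \cite{We}.

For $F\in\{\QQ,\CC\}$ let $\Omega^p_F$ be the cdh sheaf associated to the K\"ahler $p$-forms over $F$, and let $\Omega_F^{\le p}$ be the complex $\Omega_F^0\to\cdots\to\Omega^p_F$. Let $HC_\cdh$ be the cdh sheafification of $HC$. We will use the following known results.

\begin{theorem}\label{th:known}\leavevmode
\begin{enumerate}
\item\label{k1} \cite[\S2]{CHW} If $V$ is smooth then $HC(V)\simeq HC_\cdh(V)$ and $H^q(V,\Omega^p_{V/F})=H^q_\cdh(V,\Omega^p_F)$.
\item\label{k2} \cite[\S2]{CHW} For every scheme $V$ the group $\HH^{2p-i}_\cdh(V,\Omega_\QQ^{\le p})$ is a direct summand of $\pi_iHC_\cdh(V)$, naturally in $V$.
\item\label{k3} \cite{CHSW,Ha} The functors $\Kinf$, $HP$ and $KH$ satisfy cdh descent on schemes.
\end{enumerate}
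\end{theorem}

By \eqref{k1} the cdh cohomology of $\Omega^p_\CC$ can be computed on a hyperresolution, so it is the cohomology of the Du Bois complex $\underline{\Omega}^p$ \cite{DB}. We need two standard consequences. First, in the notation of the introduction (see \cite{St}),
\begin{equation}\label{eq:db}
H^q_\cdh(Y,\Omega^p_\CC)=H^q(X,\Omega_X^p(\log E)(-E))\qquad\text{for $q>0$.}
\end{equation}
Second, if $V$ is proper then its Hodge to de Rham spectral sequence degenerates \cite{DB}, and hence
\begin{equation}\label{eq:hodge}
H^j(V^{\mathrm{an}},\CC)\to \HH^j_\cdh(V,\Omega_\CC^{\le p})\quad\text{is surjective.}
\end{equation}

A priori $HC_\cdh$ is functorial only for morphisms of schemes. We extend it to dg categories as follows.

\begin{proposition}\label{prop:G}
There is a Morita invariant functor $G$ from small $\QQ$-linear dg categories to spectra, together with a natural map $HC\to G$, such that the following hold.
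\begin{enumerate}
\item $HC\to G$ is an equivalence on smooth schemes and on noetherian $\QQ$-algebras of finite global dimension.
\item On schemes, $HC\to G$ induces an equivalence $HC_\cdh\simeq G$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\Krel$ be the fibre of $K\to HN\to HP$. Since the fibre of $HN\to HP$ is $\Sigma HC$, we have a cofibre sequence
\[
\Kinf\to \Krel\to \Sigma HC.
\]
Define $\Sigma G$ as the cofibre of the composite $\Kinf\to\Krel\to h\Krel$. This gives a map $HC\to G$, which is an equivalence whenever $\Krel\to h\Krel$ is.

On $\QQ$-algebras $HP$ is homotopy invariant \cite{Go}, and by Zariski descent the same holds on schemes. So in both cases $HP\simeq hHP$, and $h\Krel$ is the fibre of a map $KH\to HP$. It follows that $HC\to G$ is an equivalence on every algebra or scheme for which $K\to KH$ is one. This applies to regular noetherian rings, commutative or not, and to smooth schemes \cite{We}, which proves (1).

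By Theorem \ref{th:known}\eqref{k3} the functor $G$ satisfies cdh descent on schemes. Hence $HC\to G$ factors through a map $HC_\cdh\to G$. By (1) and Theorem \ref{th:known}\eqref{k1} this map is an equivalence on smooth schemes. By resolution of singularities and induction on the dimension it is an equivalence on all schemes.
\end{proof}

\section{Proofs}
We begin with the variety $Z$ of Theorem \ref{th:fano}. Put $N=n-3\ge 3$ and $P=\PP^4\times\PP^N$. Then $Z\subset P$ has equation $\sum_{i=0}^N f_i(x)y_i=0$, where the $f_i$ are general quartics. It is smooth by Bertini's theorem, and it is Fano since $\omega_Z^{-1}=\Oscr_Z(1,N)$ by adjunction. We claim that
\begin{equation}\label{eq:nonzero}
H^2(Z,\Omega^1_Z\otimes\omega_Z^{-1})\neq 0.
\end{equation}

The bundles $\Oscr(-3)$ and $\Omega^1(-3)$ on $\PP^4$ are acyclic, the latter by the Euler sequence. By the K\"unneth formula $\Oscr_P(-3,N-1)$ and $\Omega^1_P(-3,N-1)$ are therefore acyclic. Moreover $\Omega^1_P(1,N)$ has no higher cohomology. The sequence
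\[
0\to \Omega^1_P(-3,N-1)\to\Omega^1_P(1,N)\to\Omega^1_P(1,N)|_Z\to 0
\]
then shows that $\Omega^1_P(1,N)|_Z$ has no higher cohomology. Now we use the sequences
\begin{gather*}
0\to\Oscr_Z(-3,N-1)\to \Omega^1_P(1,N)|_Z\to\Omega_Z^1(1,N)\to 0,\\
0\to\Oscr_P(-7,N-2)\to\Oscr_P(-3,N-1)\to\Oscr_Z(-3,N-1)\to 0.
\end{gather*}
They give
\[
H^2(Z,\Omega^1_Z(1,N))\cong H^3(Z,\Oscr_Z(-3,N-1))\cong H^4(P,\Oscr_P(-7,N-2)).
\]
The last space is $H^4(\PP^4,\Oscr(-7))\otimes H^0(\PP^N,\Oscr(N-2))$, which has dimension $15\binom{2N-2}{N}$. This proves \eqref{eq:nonzero}.

\begin{proof}[Proof of Theorem \ref{th:fano}\eqref{f1}]
Let $\rho:Z\to\PP^4$ be the projection. For an integer $c$ consider the line bundles
\begin{equation}\label{eq:coll}
\Oscr_Z(a+cb,b),\qquad 0\le a\le 4,\quad 0\le b\le N-1,
\end{equation}
ordered first by $b$ and then by $a$. The sequence
\[
0\to\Oscr_P(-4,b-1)\to\Oscr_P(0,b)\to\Oscr_Z(0,b)\to0
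\]
shows that $R\rho_*\Oscr_Z(0,b)$ is zero for $-N<b<0$, that it equals $\Oscr_{\PP^4}$ for $b=0$, and that it is a sheaf for $b>0$. Hence \eqref{eq:coll} is an exceptional collection, and by Serre vanishing it is strong for $c\gg 0$.

If $N\ge 4$ then the $f_i$ have no common zero and $\rho$ is a $\PP^{N-1}$-bundle. So \eqref{eq:coll} is full by Beilinson's theorem and the projective bundle formula.

If $N=3$ then the $f_i$ cut out a reduced set $B$ of $256$ points. For $x\in B$ put $F_x=\rho^{-1}(x)\cong\PP^3$. By \cite[Proposition 2.10]{Or} the sheaves $\Oscr_{F_x}$ are exceptional and mutually orthogonal, and there is a semi-orthogonal decomposition
\[
D^b(Z)=\langle (\Oscr_{F_x})_{x\in B},D_1,D_2,D_3\rangle,\qquad D_b=L\rho^*D^b(\PP^4)\otimes\Oscr_Z(0,b).
\]
We twist by $\Oscr_Z(0,-1)$ and then move the first component to the end, which tensors it with $\omega_Z^{-1}$. We find that \eqref{eq:coll}, followed by the sheaves $\Oscr_{F_x}(2)$, is a full exceptional collection. It is strong because $H^{>0}(\PP^3,\Oscr(2-b))=0$ for $0\le b\le 2$.
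\end{proof}

\begin{proof}[Proof of Theorem \ref{th:fano}\eqref{f2}]
Put $L=\omega_Z^{-1}$ and let $g:X=\Tot(\omega_Z)\to Z$ be the projection. We have $g_*\Oscr_X=\bigoplus_{j\ge0}L^j$ and an exact sequence
\[
0\to g^*\Omega^1_Z\to\Omega^1_X\to g^*L\to 0.
\]
By Kodaira vanishing $H^1(X,g^*L)=0$, so \eqref{eq:nonzero} implies $H^2(X,\Omega^1_X)\ne0$. The Hochschild--Kostant--Rosenberg theorem then gives $HH_{-1}(X/\CC)\neq 0$.

A dg algebra without cohomology in positive degrees has $HH_{-1}=0$, as one sees from the bar complex of its truncation. By Morita invariance, $\Perf(X)$ therefore has no generator $T'$ with $\Ext^{>0}_X(T',T')=0$. In particular it has no tilting object. Since $g$ is affine, $g^*$ sends generators to generators. So there is no generator $T$ of $D^b(Z)$ such that
\begin{equation}\label{eq:geom}
\Ext^{>0}_Z(T,T\otimes L^j)=0\qquad\text{for all $j\ge0$.}
\end{equation}
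The sum of a thread of a geometric helix satisfies \eqref{eq:geom} by definition, so there is no such helix.

Finally assume $D^b(Z)\cong D^b(A)$ with $A$ finite dimensional of global dimension $\le n$. Comparing Serre functors, we see that $-\otimes L$ corresponds to $\RHom_A(A^*,-)[n]$. This functor preserves complexes with cohomology in degrees $\le0$. Hence the object corresponding to $A$ satisfies \eqref{eq:geom}, a contradiction.
\end{proof}

For the remaining statements we have to work without a derived equivalence. Its role is taken by the next result, in which the singularities need not be isolated.

\begin{proposition}\label{prop:zero}
Let $Y=\Spec R$ be a normal affine variety which has a weak NCR and let $\pi:X\to Y$ be a projective resolution. Then
\[
\pi^*:\HH^m_\cdh(Y,\Omega_\QQ^{\le p})\to\HH^m_\cdh(X,\Omega_\QQ^{\le p})
\]
is zero for $m>2p$.
\end{proposition}
\begin{proof}
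Let $\Lambda$ be a weak NCR and put $\Escr=\Lambda\otimes_R\Oscr_X$, where the tensor product is not derived. This is a coherent sheaf with a left action of $\Lambda$. It is perfect since $X$ is smooth, and its rank $r$ is positive since $\Lambda$ is faithful. The composite of the dg functors
\[
\Perf(R)\xrightarrow{\ -\otimes_R\Lambda\ }\Perf(\Lambda)\xrightarrow{\ -\otimes_\Lambda\Escr\ }\Perf(X)
\]
is $L\pi^*(-)\otimes^L_{\Oscr_X}\Escr$. Applying $\pi_iG$ and using Proposition \ref{prop:G}, we obtain a commutative diagram
\[
\xymatrix@C=4em{
\pi_iHC_\cdh(Y)\ar[r]\ar[d]_{\pi^*}&HC_i(\Lambda)\ar[d]\\
HC_i(X)\ar[r]_{-\otimes^L\Escr}&HC_i(X).
}
\]
By additivity, tensoring with perfect complexes makes the $\QQ$-vector space $HC_i(X)$ into a module over $K_0(X)$. The class $[\Escr]-r\in K_0(X)$ has rank zero and is therefore nilpotent. Hence the bottom arrow is invertible.

Since $\Lambda$ is an ordinary algebra, $HC_i(\Lambda)=0$ for $i<0$. So the left arrow is zero for $i<0$. It remains to take $i=2p-m$ and to apply Theorem \ref{th:known}\eqref{k1} and \eqref{k2}.
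\end{proof}

For isolated singularities Hodge theory shows that the corresponding map over $\CC$ is injective. This does not require an NCR.

\begin{lemma}\label{lem:inj}
Let $Y$, $S$, $X$, $E$ be as in the introduction. Then
\[
\pi^*:\HH^m_\cdh(Y,\Omega_\CC^{\le p})\to\HH^m_\cdh(X,\Omega_\CC^{\le p})
\]
is injective for $m>2p$.
\end{lemma}
\begin{proof}
Write $\HH^j(V)=\HH^j_\cdh(V,\Omega^{\le p}_\CC)$. Since $\HH^m(S)=0$, cdh descent gives an exact sequence
\[
\HH^{m-1}(X)\oplus\HH^{m-1}(S)\to\HH^{m-1}(E)\to\HH^m(Y)\to\HH^m(X).
\]
We must show that the first map is surjective. If $m=1$ then $p=0$, and $\HH^0(S)\to \HH^0(E)$ is bijective because $Y$ is normal, so that the fibres of $\pi$ are connected. In all other cases $j=m-1$ satisfies $j>p$.

Choose a Stein neighbourhood $Y'$ of $S$ such that $X'=\pi^{-1}(Y')$ deformation retracts onto $E$. The restriction map $\HH^j(X)\to\HH^j(E)$ factors as
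\[
\HH^j(X,\Omega_X^{\le p})\xrightarrow{\ \alpha\ }\HH^j(X',\Omega_{X'}^{\le p})\xrightarrow{\ \beta\ }\HH^j(E),
\]
with holomorphic forms in the middle. The map $\beta$ is surjective, because its composite with
\[
H^j(E^{\mathrm{an}},\CC)=H^j(X',\CC)\to \HH^j(X',\Omega_{X'}^{\le p})
\]
is the surjection \eqref{eq:hodge}.

For $b>0$ the sheaves $R^b\pi_*\Omega_X^a$ are supported on $S$. By relative GAGA the maps $H^b(X,\Omega_X^a)\to H^b(X',\Omega^a_{X'})$ are therefore bijective for $b>0$. Filtering by $a\in\{0,\dots,p\}$, we see that the cone of
\[
R\Gamma(X,\Omega_X^{\le p})\to R\Gamma(X',\Omega^{\le p}_{X'})
\]
has no cohomology in degrees $>p$. As $j>p$, the map $\alpha$ is surjective too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:van}\eqref{v1}]
By \eqref{eq:db} we have to show that $H^q_\cdh(Y,\Omega^p_\CC)=0$ for $q>p$. We use induction on $p$, so we assume
\begin{equation}\label{eq:ind}
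H^b_\cdh(Y,\Omega^a_\CC)=0\qquad\text{for $a<p$ and $b>a$.}
\end{equation}
This is vacuous for $p=0$. Fix $q>p$, put $m=p+q$ and consider the commutative diagram
\[
\xymatrix{
H^q_\cdh(Y,\Omega^p_\QQ)\ar[r]\ar[d]_u&\HH^m_\cdh(Y,\Omega_\QQ^{\le p})\ar[r]^{\pi^*}\ar[d]&\HH^m_\cdh(X,\Omega_\QQ^{\le p})\ar[d]\\
H^q_\cdh(Y,\Omega^p_\CC)\ar[r]_v&\HH^m_\cdh(Y,\Omega_\CC^{\le p})\ar[r]_{\pi^*}&\HH^m_\cdh(X,\Omega_\CC^{\le p}).
}
\]
The upper $\pi^*$ is zero by Proposition \ref{prop:zero} and the lower one is injective by Lemma \ref{lem:inj}. Hence $vu=0$, and it is enough to prove that $v$ is injective and $u$ is surjective.

The kernel of $v$ is a quotient of $\HH^{m-1}_\cdh(Y,\Omega_\CC^{\le p-1})$. This group is filtered by subquotients of the groups $H_\cdh^{m-1-a}(Y,\Omega^a_\CC)$ with $a<p$. These vanish by \eqref{eq:ind}, since $m-1-a\ge q>a$.

The map of cdh sheaves $\Omega^p_\QQ\to\Omega^p_\CC$ is surjective, and its kernel has a finite filtration with quotients
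\[
\Omega^{p-a}_{\CC/\QQ}\otimes_\CC\Omega^a_\CC,\qquad 0\le a<p,
\]
where $\Omega^{p-a}_{\CC/\QQ}$ is the vector space of absolute differential forms of the field $\CC$. Indeed this is true on smooth schemes, and every scheme is cdh-locally smooth. As cdh cohomology commutes with direct sums, \eqref{eq:ind} shows that $H^{q+1}_\cdh(Y,-)$ vanishes on this kernel. So $u$ is surjective.
\end{proof}

\begin{proof}[Proofs of Theorems \ref{th:van}\eqref{v2} and \ref{th:fano}\eqref{f3}]
Let $R=R(Z,L)$. Take for $S$ the vertex, for $X$ the total space of $L^{-1}$ and for $E$ the zero section. Then $\Omega^p_X(\log E)$ is the pullback of a vector bundle $A^p$ on $Z$ which fits into an exact sequence
\[
0\to\Omega^p_Z\to A^p\to\Omega_Z^{p-1}\to0,
\]
and
\[
H^q(X,\Omega^p_X(\log E)(-E))=\bigoplus_{j>0}H^q(Z,A^p\otimes L^j).
\]
By Theorem \ref{th:van}\eqref{v1} the connecting map
\[
H^{q-1}(Z,\Omega^{p-1}_Z\otimes L^j)\to H^q(Z,\Omega^p_Z\otimes L^j)
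\]
is therefore surjective for $q>p$ and $j>0$. Theorem \ref{th:van}\eqref{v2} follows by induction on $p$, starting from $\Omega_Z^{-1}=0$.

For the variety of Theorem \ref{th:fano} and $L=\omega_Z^{-1}$, this vanishing fails at $(p,q,j)=(1,2,1)$ by \eqref{eq:nonzero}. This proves Theorem \ref{th:fano}\eqref{f3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:van}\eqref{v3}]
Put $k=\lfloor d/2\rfloor-1$ and let $0\le p\le k$. For isolated complete intersection singularities one has $b^{p,q}=0$ when $p+q<d-1$ \cite{St}. If instead $p+q\ge d-1$ then $q>p$, because $2p\le d-2$. In that case $b^{p,q}=0$ by Theorem \ref{th:van}\eqref{v1}. So by \eqref{eq:db} the complex $\underline{\Omega}^p_Y$ is a sheaf. It is $\Oscr_Y$ for $p=0$ and $\pi_*\Omega^p_X(\log E)(-E)$ for $p>0$, and hence it is torsion free.

On the other hand $\Omega_Y^p$ has depth at least $d-p\ge2$ at the singular points \cite{Gr}. The natural map $\Omega^p_Y\to\underline{\Omega}^p_Y$ is an isomorphism away from these points, so it is an isomorphism everywhere. In other words $Y$ is $k$-Du Bois. For hypersurfaces this implies that the minimal exponent is at least $k+1=\lfloor d/2\rfloor$ \cite{JKSY}.

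At a singular point of multiplicity $e$ the minimal exponent is at most $(d+1)/e$ \cite[Theorem E]{MP}. So $e\ge3$ requires $3\lfloor d/2\rfloor\le d+1$, which leaves only $d=2,3,5$.
\end{proof}

\begin{thebibliography}{CHWW}

\bibitem[BS]{BS} T.~Bridgeland and D.~Stern, \emph{Helices on del Pezzo surfaces and tilting Calabi--Yau algebras}, Adv. Math. \textbf{224} (2010).

\bibitem[BH]{BH} R.-O.~Buchweitz and L.~Hille, \emph{Hochschild (co-)homology of schemes with tilting object}, Trans. Amer. Math. Soc. \textbf{365} (2013).

\bibitem[CT]{CT} D.-C.~Cisinski and G.~Tabuada, \emph{Symmetric monoidal structure on non-commutative motives}, J. K-Theory \textbf{9} (2012).

\bibitem[CHSW]{CHSW} G.~Corti\~nas, C.~Haesemeyer, M.~Schlichting and C.~Weibel, \emph{Cyclic homology, cdh-cohomology and negative $K$-theory}, Ann. of Math. \textbf{167} (2008).

\bibitem[CHWW]{CHWW} G.~Corti\~nas, C.~Haesemeyer, M.~Walker and C.~Weibel, \emph{Bass' $NK$ groups and cdh-fibrant Hochschild homology}, Invent. Math. \textbf{181} (2010).

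\bibitem[CHW]{CHW} G.~Corti\~nas, C.~Haesemeyer and C.~Weibel, \emph{$K$-regularity, cdh-fibrant Hochschild homology, and a conjecture of Vorst}, J. Amer. Math. Soc. \textbf{21} (2008).

\bibitem[DITV]{DITV} H.~Dao, O.~Iyama, R.~Takahashi and C.~Vial, \emph{Non-commutative resolutions and Grothendieck groups}, J. Noncommut. Geom. \textbf{9} (2015).

\bibitem[DB]{DB} Ph.~Du Bois, \emph{Complexe de de Rham filtr\'e d'une vari\'et\'e singuli\`ere}, Bull. Soc. Math. France \textbf{109} (1981).

\bibitem[El]{El} R.~Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{6} (1973).

\bibitem[Go]{Go} T.~Goodwillie, \emph{Cyclic homology, derivations, and the free loopspace}, Topology \textbf{24} (1985).

\bibitem[Gr]{Gr} G.-M.~Greuel, \emph{Der Gauss-Manin-Zusammenhang isolierter Singularit\"aten von vollst\"andigen Durchschnitten}, Math. Ann. \textbf{214} (1975).

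\bibitem[Ha]{Ha} C.~Haesemeyer, \emph{Descent properties of homotopy $K$-theory}, Duke Math. J. \textbf{125} (2004).

\bibitem[HN]{HN} N.~Hanihara and Y.~Nakajima, \emph{Non-commutative crepant resolutions via higher rank vector bundles}, arXiv:2611.35649.

\bibitem[JKSY]{JKSY} S.-J.~Jung, I.-K.~Kim, M.~Saito and Y.~Yoon, \emph{Higher Du Bois singularities of hypersurfaces}, Proc. Lond. Math. Soc. \textbf{125} (2022).

\bibitem[Ke]{Ke} B.~Keller, \emph{On the cyclic homology of ringed spaces and schemes}, Doc. Math. \textbf{3} (1998).

\bibitem[MP]{MP} M.~Musta\c{t}\u{a} and M.~Popa, \emph{Hodge ideals for $\QQ$-divisors, $V$-filtration, and minimal exponent}, Forum Math. Sigma \textbf{8} (2020).

\bibitem[NV]{NV} A.~Nordskova and M.~Van den Bergh, \emph{NCCRs of cones over del Pezzo surfaces}, arXiv:2604.11319.

\bibitem[Or]{Or} D.~Orlov, \emph{Triangulated categories of singularities and equivalences between Landau--Ginzburg models}, Sb. Math. \textbf{197} (2006).

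\bibitem[SV]{SV} J.~T.~Stafford and M.~Van den Bergh, \emph{Noncommutative resolutions and rational singularities}, Michigan Math. J. \textbf{57} (2008).

\bibitem[St]{St} J.~Steenbrink, \emph{Du Bois invariants of isolated complete intersection singularities}, Ann. Inst. Fourier \textbf{47} (1997).

\bibitem[To]{To} R.~Tomonaga, \emph{Weak del Pezzo surfaces are characterized by the existence of $2$-tilting bundles}, arXiv:2510.26199.

\bibitem[VdB]{VdB} M.~Van den Bergh, \emph{Non-commutative crepant resolutions}, The legacy of Niels Henrik Abel, Springer, Berlin, 2004.

\bibitem[We]{We} C.~Weibel, \emph{Homotopy algebraic $K$-theory}, Contemp. Math. \textbf{83} (1989).

\end{thebibliography}
\end{document}
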